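\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\vt}{\vartheta}
\newcommand{\Eloc}{E_{\textnormal{loc.}}}
\newcommand{\Eunif}{E_{\textnormal{unif.}}}
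\DeclareMathOperator{\Nm}{N}

\begin{document}
\title{On irrational quadratic forms in four prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\lambda_1x_1^2+\dots+\lambda_4x_4^2$ be an indefinite irrational form for which $\lambda_1/\lambda_2$ and $\lambda_3/\lambda_4$ are rational. We prove that the values of $F$ at primes are dense in $\R$. In particular, this holds for $p_1^2+p_2^2-\theta(p_3^2+p_4^2)$ with any irrational $\theta>0$. Earlier results of this kind needed five variables. The proof combines a level of distribution for the lattice points in a thin irrational strip with a version of the averaging argument of Green and Peluse that works inside a quadratic Bohr set.
\end{abstract}

\maketitle

\section{Introduction}

Oppenheim's conjecture, in its final form, states that a non-degenerate indefinite quadratic form in at least three variables takes a dense set of values at integer points, unless it is proportional to a rational form. Davenport and Heilbronn \cite{DH} treated diagonal forms in five variables by adapting the circle method to inequalities. Below five variables, progress was for a long time confined to special families. Watson \cite{Wa} dealt with certain ternary and quaternary forms, and Iwaniec \cite{Iw77} used the sieve to obtain small values of $x_1^2+x_2^2-\theta(x_3^2+x_4^2)$. The full conjecture was proved by Margulis \cite{Ma} by means of homogeneous dynamics.

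Much less is known when the variables are required to be prime. Schwarz \cite{Sc} proved in 1963 that five primes suffice for diagonal forms, and Vaughan \cite{Va74} and Harman \cite{Ha}, among others, obtained polynomial rates of approximation. The number five has not been reduced. With four squares, even square-root cancellation in every exponential sum leaves the minor arcs larger than the main term. The results with fewer variables therefore average over the target \cite{CF,Ha}, average over a coefficient \cite{GK}, or replace one square by a much smaller power. For example, Gambini \cite{Ga} treats three squares of primes together with a $k$-th power of a prime for $1<k<7/6$.

For equations, the barrier of five variables was broken very recently. Green and Peluse \cite{GP} proved that every large $N\equiv4\pmod{24}$ is a sum of four squares of primes, and they report a simultaneous proof by Ding, Li, Liu, Sun and Zhao. They force $p_1^2+p_2^2$ and $p_3^2+p_4^2$ to have many split prime factors, and average over the resulting representations using Gowers norms. Related ideas occur in the work of Sun \cite{Su} and of Green and Sawhney \cite{GS}. The main term in \cite{GP} comes from Kloosterman's asymptotic formula for integer points on the sphere in residue classes, which has no direct counterpart for an irrational form.

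Here we prove Oppenheim's conjecture in prime variables for every diagonal quaternary form whose coefficients fall into two commensurable pairs. This class contains all of Iwaniec's forms. Apart from irrationality, nothing is assumed about the ratio between the two pairs.

Our starting point is the averaging device of \cite{GP}. In place of Kloosterman's theorem we use a sieve on the lattice points of a thin strip with irrational slope. A single pair of moduli can be badly behaved in such a strip, but after summing over the moduli we obtain an essentially optimal level of distribution. The sieve yields only a lower bound, and says nothing about where its solutions lie. We therefore have to show that almost every point of a sparse quadratic Bohr set can be moved to a point with prime coordinates.

\vspace{4mm}

Let $\lambda_1,\dots,\lambda_4$ be non-zero real numbers and put
\[
F(\mathbf x)=\lambda_1x_1^2+\lambda_2x_2^2+\lambda_3x_3^2+\lambda_4x_4^2 .
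\]
Throughout the paper we assume that
\begin{equation}\label{pairs}
\lambda_1/\lambda_2\in\Q,\qquad \lambda_3/\lambda_4\in\Q,\qquad \theta:=\lambda_1/\lambda_3\notin\Q .
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $F$ is indefinite and satisfies \eqref{pairs}, then for every real $\eta$ the inequality
\[
\left|\lambda_1p_1^2+\lambda_2p_2^2+\lambda_3p_3^2+\lambda_4p_4^2-\eta\right|<\exp\big(-(\log\max_jp_j)^c\big)
\]
has infinitely many solutions in primes $p_1,p_2,p_3,p_4$.
\end{theorem}

This follows from a statement at a single scale, which also covers definite forms. For $0<\kappa\le1/3$, call $X$ \emph{$\kappa$-regular} if
\[
\|n\theta\|\ge X^{\kappa-1}\qquad\text{for all integers }1\le n\le X^{\kappa}.
\]

\begin{theorem}\label{scale}
There is an absolute constant $c>0$ with the following property. Let $F$ satisfy \eqref{pairs}. Let $\vs_1$ be the sign of $\lambda_1$ or of $\lambda_2$, and let $\vs_2$ be the sign of $\lambda_3$ or of $\lambda_4$. Suppose that $X$ is $\kappa$-regular and sufficiently large in terms of $F$ and $\kappa$, and that
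\begin{equation}\label{target}
\left|\eta-\tfrac32(\vs_1+\vs_2)X\right|\le X/2 .
\end{equation}
Then at least $X^{1-o(1)}$ quadruples of primes $p_j\le X^{1/2+o(1)}$ satisfy
\[
|F(\mathbf p)-\eta|<\exp\big(-(\log X)^c\big).
\]
\end{theorem}

If $q$ is a large denominator of a convergent to $\theta$, then $\|n\theta\|>1/(2q)$ for $1\le n<q$, so $X=q^2$ is $\frac13$-regular. When $F$ is indefinite we can choose $\vs_1=-\vs_2$, and \eqref{target} then holds for any fixed $\eta$ once $X$ is large. Thus Theorem \ref{scale} implies Theorem \ref{main}.

\subsection{Applications}

\subsubsection{\textbf{Iwaniec's forms}} The simplest case of Theorem \ref{main} is the following. As far as we know, it is new even for $\xi=\sqrt2$.

\begin{corollary}\label{iwaniec}
For every irrational $\xi>0$, the numbers $p_1^2+p_2^2-\xi(p_3^2+p_4^2)$ are dense in $\R$.
\end{corollary}

\subsubsection{\textbf{Beatty sequences}} Approximating $\beta-\frac12$ in Corollary \ref{iwaniec} gives the next result.

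\begin{corollary}
Let $\xi>0$ be irrational and let $\beta$ be real. There are infinitely many $n$ such that $n$ and $\lfloor\xi n+\beta\rfloor$ are both sums of two squares of primes.
\end{corollary}

\subsubsection{\textbf{Gaps between values of definite forms}} Davenport and Lewis \cite{DL} conjectured that the gaps between the values of a positive irrational form in at least five integer variables tend to zero, and G\"otze \cite{Go} proved this. If $\|n\theta\|\gg n^{-A}$ for some $A\ge1$, then every large $X$ is $\kappa$-regular with $\kappa=1/(A+2)$. Taking $X=\eta/3$ in Theorem \ref{scale} and decreasing $c$, we obtain an analogue in four prime variables.

\begin{theorem}\label{definite}
Let $F$ be positive definite and satisfy \eqref{pairs}, and suppose that $\theta$ is not a Liouville number. Then for every sufficiently large real $\eta$ there are primes with
\[
|F(\mathbf p)-\eta|<\exp\big(-(\log\eta)^c\big).
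\]
\end{theorem}

\vspace{2mm}
\textbf{Remarks.}
\begin{enumerate}
\item Both rational ratios in \eqref{pairs} are used in the proof. The problem for an arbitrary irrational diagonal form in four prime variables remains open. We have also not removed the Liouville condition from Theorem \ref{definite}.
\item As in \cite{GP}, the solutions that we find are atypical, and the method gives no asymptotic formula.
\item We do not use the recent exclusion of Siegel zeros that is invoked in \cite{GP}. A possible exceptional zero is dealt with in Lemma \ref{model}.
\end{enumerate}

\subsection*{Notations}
We write $\cL=\log X$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The letters $p$ and $\ell$ denote primes, $P(y)=\prod_{\ell<y}\ell$, and $\tau$ is the divisor function. Implied constants may depend on $F$ and $\kappa$ unless they are called absolute. From now on $X$ is large and $\kappa$-regular. We use the even functions
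\[
\Lambda'(n)=\mathbf 1_{|n|\text{ prime}}\log|n|,\qquad
\Lambda_y(n)=\mathbf 1_{(n,P(y))=1}\prod_{\ell<y}\Big(1-\frac1\ell\Big)^{-1}.
\]

\section{Outline of the proof}

\subsection{Initial reduction}
For this sketch take $F=x_1^2+x_2^2-\xi(x_3^2+x_4^2)$. Let $k$ be a small power of $\cL$, and let $\Gamma$ be a set of $2^k$ Gaussian integers of a common norm $D=\exp(O(k^2))$. Suppose that
\begin{equation}\label{sketch}
|Dm_1-\xi Dm_2-\eta|<\ve,\qquad m_1=|\alpha_1|^2,\quad m_2=|\alpha_2|^2 .
\end{equation}
For any $\gamma_1,\gamma_2\in\Gamma$, the coordinates of $\gamma_1\alpha_1$ and $\gamma_2\alpha_2$ then solve $|F-\eta|<\ve$. We look for many solutions of \eqref{sketch}, and then show that for almost all of them some choice of $\gamma_1,\gamma_2$ makes the four coordinates prime.

\subsection{The main term}
Counting the points of the strip \eqref{sketch} with $d_1\mid m_1$ and $d_2\mid m_2$ leads to the quantities $\|j\xi d_1/d_2\|^{-1}$. We have no control over these individually. In the sum over the moduli, however, $jd_1$ and the multiple of $d_2$ nearest to $\xi jd_1$ can each be treated as one variable, and only the approximation properties of $\xi$ remain. This gives the level $d_1d_2\le X^{1-o(1)}$. The linear sieve then removes the prime factors $\ell\equiv3\pmod4$ up to $X^{1/2-\sigma}$, and leaves a proportion $\gg\sigma/\cL$ of the strip. Any remaining factors of this kind occur in pairs, and they affect only a proportion $O(\sigma^{3/2}/\cL)$.

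\subsection{The error term}
The number of $\gamma$ for which $\gamma\alpha$ has prime coordinates should be about $2^k/\cL^2$. A variance estimate can save at most $2^k$, whereas the relevant $\alpha$ lie in a Bohr set of density $\ve/D$, which is far below $2^{-k}$. The variance must therefore be computed inside that set. Its Fourier expansion brings in quadratic phases, and these do not affect control by the $U^3$ norm.

This replaces the primes by integers free of prime factors below $z\approx\exp(\cL^{1/10})$. The set $\Gamma$ is too small to be sifted that far. We choose it at random, so that it can be sifted up to a small power $w$ of $2^k$ for each individual $\alpha$. A second variance estimate handles the primes between $w$ and $z$.

\section{Preliminaries}

\subsection{Rational approximation}
The regularity of $X$ enters only through the next lemma, which is symmetric in $\theta$ and $1/\theta$.

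\begin{lemma}\label{dioph}
Let $\xi=(n_1/n_2)\theta^{\pm1}$ with integers $0<|n_1|,|n_2|\le X^{\kappa/10}$. Then $\xi$ lies within $q^{-2}$ of a reduced fraction whose denominator satisfies $X^{\kappa/2}\le q\le X^{1-\kappa/2}$.
\end{lemma}

\begin{proof}
Dirichlet's theorem gives coprime $a,q$ with $q\le X^{1-\kappa/2}$ and $|q\xi-a|\le X^{\kappa/2-1}$. Suppose that $q<X^{\kappa/2}$. According to the sign of the exponent, $qn_1\theta-an_2$ or $qn_1-an_2\theta$ is $O(X^{3\kappa/5-1})$. In either case $\|n\theta\|\ll X^{3\kappa/5-1}$ for some $1\le n\ll X^{3\kappa/5}$, which contradicts regularity.
\end{proof}

\subsection{Sieves}
Let $\cA$ be a finite set carrying non-negative weights, with a subset $\cA_\ell$ attached to each prime $\ell<y$. For $d\mid P(y)$, write the mass of $\bigcap_{\ell\mid d}\cA_\ell$ as $g(d)\cM+\mathfrak r_d$, where $g$ is multiplicative and $0\le g(\ell)<1$. Let $S$ be the mass of the elements lying in no $\cA_\ell$, and put $V=\prod_{\ell<y}(1-g(\ell))$. We use the fundamental lemma and the linear sieve in the following forms; see \cite[Theorems 6.9 and 11.13, and \S12.1]{FI10}.

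\begin{lemma}\label{sieve}
\textup{(i)} If $g(\ell)\le\min(5/\ell,2/3)$ for all $\ell$, then for $s\ge1$ we have, with absolute constants,
\[
S=\cM V\big(1+O(e^{-s})\big)+O\Big(\sum_{d\mid P(y),\,d\le y^s}|\mathfrak r_d|\Big).
\]
\textup{(ii)} Suppose that $\prod_{u\le\ell<v}(1-g(\ell))^{-1}\le\frac{\log v}{\log u}\big(1+O(\frac1{\log u})\big)$ for $2\le u<v\le y$. Then for $2\le s\le3$ and $y\to\infty$,
\[
S\ge\cM V\big(\log(s-1)+o(1)\big)-\sum_{d\mid P(y),\,d\le y^s}|\mathfrak r_d| .
\]
\end{lemma}

\subsection{Gowers norms}
We write $\|\cdot\|_{U^3[Y]}$ for the normalised Gowers norm on $[1,Y]$, as in \cite[Definition 1.1]{TT}. By a \emph{box} we mean a set
\begin{equation}\label{box}
\cB=\{(u,v)\in\Z^2:\ |u-h_0v|\le U_1,\ |v|\le U_2\},\qquad h_0\in\Z .
\end{equation}
The following is the usual generalised von Neumann inequality, as used in \cite[\S2]{GP}, with a quadratic phase added.

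\begin{lemma}\label{gvn}
Let $\cB\subset[-Y,Y]^2$ be a box. Let $L_0,\dots,L_3$ be pairwise non-proportional integral linear forms, with coefficients bounded by $Y^{1/2}$, which map $\cB$ into $[-Y,Y]$. Let $f_0$ be even with $f_0(0)=0$, and let $|f_1|,|f_2|,|f_3|\le1$ on $[-Y,Y]$. Then, uniformly in the real binary quadratic form $\Psi$,
\[
\sum_{\alpha\in\cB}e(\Psi(\alpha))\prod_{j=0}^3f_j(L_j(\alpha))\ll Y^2(\log Y)^2\|f_0\|_{U^3[Y]} .
\]
\end{lemma}

\begin{proof}
The squares $L_1^2,L_2^2,L_3^2$ span the binary quadratic forms, so $e(\Psi)$ can be absorbed into $f_1,f_2,f_3$. Take a prime $p\in(10Y,20Y]$ and regard each $f_j\mathbf 1_{[-Y,Y]}$ as a function on $\F_p$. The forms remain pairwise independent modulo $p$. The indicator of $\cB$ on $\F_p^2$ has Fourier coefficients of total mass $O((\log Y)^2)$, and each character of $\F_p^2$ can be absorbed into $f_1$ and $f_2$. It therefore suffices to bound the mean of $\prod_jf_j(L_j(\alpha))$ over $\F_p^2$.

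For $j=1,2,3$ choose $\alpha_j\in\F_p^2$ with $L_j(\alpha_j)=0$ and $L_0(\alpha_j)=1$. Replace $\alpha$ by $\alpha+t_1\alpha_1+t_2\alpha_2+t_3\alpha_3$ and average over the $t_j$. The factor $f_j$ does not depend on $t_j$, so three applications of Cauchy's inequality bound the mean by $\|f_0\|_{U^3(\F_p)}\ll\|f_0\|_{U^3[Y]}$.
\end{proof}

The next lemma fixes the parameter $k$ and the constant $c$ of Theorem \ref{scale}.

\begin{lemma}\label{model}
There is an absolute $c>0$ such that, for every large $X$, some integer $k\in[\cL^c,\cL^{1/20}]$ has the following property. Put
\begin{equation}\label{Yz}
Y=X^{1/2}e^{k^3},\qquad z=\exp\big((\log Y)^{1/10}\big).
\end{equation}
Then there is an even function $\Lambda^*$ with
\[
2^{-k/20}\Lambda_z\le\Lambda^*\le2\Lambda_z,\qquad\|\Lambda'-\Lambda^*\|_{U^3[Y]}\le e^{-k^4}.
\]
\end{lemma}

\begin{proof}
We recall the Siegel model from \cite[Definition 2.1]{TT}. Fix a sufficiently small absolute $c_0>0$. A real zero $\tilde\beta>1-c_0/\log z$ of $L(s,\tilde\chi)$, with $\tilde\chi$ real and primitive of conductor $\tilde q<z$, is called exceptional at level $z$. There is at most one such zero. If it exists, put $\tilde\Lambda(n)=\Lambda_z(n)(1-\tilde\chi(n)n^{\tilde\beta-1})$. Otherwise put $\tilde\Lambda=\Lambda_z$ and $\tilde q=\infty$. For an absolute $c'>0$ we have
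\begin{equation}\label{leng}
\|\Lambda-\tilde\Lambda\|_{U^3[Y]}\ll\exp\big(-(\log Y)^{c'}\big),\qquad
\|\tilde\Lambda-\Lambda_z\|_{U^3[Y]}\ll\tilde q^{\,-c'} .
\end{equation}
The first bound is due to Leng \cite[Theorem 6]{Le} (see also \cite[Proposition 4.6]{MTW}), and the second to Tao and Ter\"av\"ainen \cite[Theorem 2.5]{TT}. Replacing the von Mangoldt function $\Lambda$ by $\Lambda'$, or changing a value at $n=1$ by $O(\log Y)$, costs $O(Y^{-1/16}\log Y)$ in norm.

Take $c=\min(c'/30,1/120)$, $k_1=\lfloor\cL^{6c}\rfloor$ and $k_2=\lfloor k_1^{1/5}\rfloor$. Let $z_j$ and $\tilde q_j$ correspond to $k=k_j$. If $\tilde q_2>2^{k_1/100}$, then \eqref{leng} shows that $k=k_2$ and $\Lambda^*=\Lambda_z$ will do.

Otherwise take $k=k_1$. If $\tilde q_1=\infty$, we can again take $\Lambda^*=\Lambda_z$. If not, the exceptional zeros at the two levels both exceed $1-2c_0/\log z_1$, so they coincide by the Landau--Page theorem. Hence $1-\tilde\beta\gg\tilde q_2^{-1}\ge2^{-k/100}$, and $1-n^{\tilde\beta-1}\ge2^{-k/20}$ for all $n\ge2$. We take $\Lambda^*(n)=\tilde\Lambda(|n|)$ for $|n|\ge2$, and $\Lambda^*(n)=\Lambda_z(n)$ for $|n|\le1$.
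\end{proof}

\section{Initial reduction: Passing to norms}

By \eqref{pairs} we can write $F=\mu_1Q_1(x_1,x_2)+\mu_2Q_2(x_3,x_4)$, where the $Q_i$ are integral diagonal forms and $\mu_1/\mu_2\in\Q\theta$. We call $Q_i$ \emph{split} if it factorises over $\Q$. After exchanging the two blocks if necessary, we may assume that if exactly one of them is split, then it is $Q_2$.

Consider one block $\mu Q$, with $Q=ax^2+by^2$ and prescribed sign $\vs$. Choose distinct primes $x_0,y_0\nmid30ab$ such that $\mu Q_0$ has sign $\vs$, where $Q_0=Q(x_0,y_0)$. Put
\[
W=30|abQ_0|,\qquad h=abW^2,\qquad \cO=\Z[\varpi]/(\varpi^2+h),\qquad \chi=\Big(\frac{-4h}{\cdot}\Big).
\]
Then $(x_0y_0,W)=1$. In the split case we write $h=-h_0^2$ with $h_0>0$, and otherwise we set $h_0=0$. We identify $\alpha=u+v\varpi\in\cO$ with $(u,v)\in\Z^2$ and define
\[
\Nm\alpha=u^2+hv^2,\qquad x(\alpha)=x_0u-bWy_0v,\qquad y(\alpha)=y_0u+aWx_0v .
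\]
The map $\alpha\mapsto(x(\alpha),y(\alpha))$ has determinant $WQ_0$, and
\begin{equation}\label{norm}
Q(x(\alpha),y(\alpha))=Q_0\Nm\alpha .
\end{equation}
It follows that $\ell\nmid x(\alpha)y(\alpha)$ in each of the two situations
\begin{equation}\label{safe}
\ell\mid W,\ \ \ell\nmid\Nm\alpha;\qquad\qquad
\ell\nmid W,\ \ \ell\mid\Nm\alpha,\ \ \alpha\not\equiv0\pmod\ell .
\end{equation}

Let $k$ be given by Lemma \ref{model}, and put $w=2^{c_1k}$, where $c_1\in(0,1/2)$ is the absolute constant chosen in Appendix \ref{appA}. We call $\alpha=u+v\varpi$ \emph{admissible} if $(u,W)=1$ and no prime below $w$ divides both $u$ and $v$. The next two results are proved in the appendices.

\begin{proposition}\label{mult}
There is a set $\Gamma\subset\cO$ of $2^k$ elements, with coordinates bounded by $e^{k^2}$ and with a common norm $D\in[2^{k^2},e^{3k^2/2}]$, such that the following hold.
\begin{enumerate}
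\item[(i)] The $2^{k+1}$ linear forms $\alpha\mapsto x(\gamma\alpha)$ and $\alpha\mapsto y(\gamma\alpha)$, for $\gamma\in\Gamma$, are pairwise non-proportional.
\item[(ii)] None of these forms vanishes identically modulo a prime. Modulo a prime dividing $W$, each is a multiple of $u$.
\item[(iii)] For every admissible $\alpha$, there are $\gg2^kk^{-4}$ elements $\gamma\in\Gamma$ for which $x(\gamma\alpha)y(\gamma\alpha)$ is coprime to $P(w)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{genus}
Suppose that $Q$ is not split. There are positive integers $G$ and $C$, depending only on $h$, with the following property. Let $m\equiv1\pmod{4hG}$ be positive, with $\chi(\ell)=1$ for all $\ell\mid m$. Then $Gm=u^2+hv^2$ with $(u,v)=(u,W)=1$ and $|u|,|v|\le C\sqrt m$.
\end{lemma}

In the split case we put $G=1$. We now restore the index $i\in\{1,2\}$ and set
\[
A_i=\mu_iQ_{0,i}G_iD_i,\quad \Delta=4|h_1h_2|G_1G_2,\quad \ve=e^{-k},\quad H=e^{2k^2},\quad R=X^{1/2}H^{-50}.
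\]
Thus $A_i$ has sign $\vs_i$, and $3\le|A_i|\le H$. Both $w$ and $H$ are $X^{o(1)}$, and both exceed every fixed power of $\cL$. Our strip, and its area, are
\[
\cS=\{(m_1,m_2)\in\Z^2:\ X<|A_1|m_1\le2X,\ \ |A_1m_1+A_2m_2-\eta|<\ve\},\qquad
\cX=\frac{2\ve X}{|A_1A_2|}\ge\frac X{H^3}.
\]
By \eqref{target}, every point of $\cS$ satisfies $0<m_i\le X_i$, where $X_i=3X/|A_i|\le X$. Each coordinate of a point of $\cS$ determines the other.

Let $\cB_i$ be the box \eqref{box}, with the value of $h_0$ belonging to $Q_i$ and with
\[
(U_1,U_2)=\begin{cases}(C_iX_i^{1/2},\,C_iX_i^{1/2})&\text{if $Q_i$ is not split},\\ (2R,\,X_i/R)&\text{if $Q_i$ is split}.\end{cases}
\]
In both cases $|\cB_i|\asymp X_i$, and the points of $\cB_i$ have coordinates $O(X^{1/2}H^{50})$. So $\cB_i\subset[-Y,Y]^2$, and the forms in Proposition \ref{mult} map $\cB_i$ into $[-Y,Y]$. Let $\cN_i$ be the set of $m\ge1$ such that $G_im$ is the norm of an admissible element of $\cB_i$, and put
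\[
M(X)=\#\big(\cS\cap(\cN_1\times\cN_2)\big).
\]

If $(m_1,m_2)\in\cS$ and $G_im_i=\Nm\alpha$, then
\begin{equation}\label{bohr}
\|\vt_i\Nm\alpha+\beta_i\|\le\delta_i,\qquad\text{where}\quad
\vt_i=\frac{A_i}{G_iA_{3-i}},\quad\beta_i=-\frac{\eta}{A_{3-i}},\quad\delta_i=\frac{\ve}{|A_{3-i}|}.
\end{equation}
Let $E_i(X)$ count the admissible $\alpha\in\cB_i$ that satisfy \eqref{bohr} and for which no $\gamma\in\Gamma_i$ makes both $|x(\gamma\alpha)|$ and $|y(\gamma\alpha)|$ prime. If some $\gamma$ does, then \eqref{norm} exhibits $A_im_i$ as a value of $\mu_iQ_i$ at primes not exceeding $Y$. Hence the number $S(X)$ of quadruples of primes $p_j\le Y$ with $|F(\mathbf p)-\eta|<\ve$ satisfies
\begin{equation}\label{decomp}
S(X)\ge M(X)-E_1(X)-E_2(X).
\end{equation}

\section{Extracting a lower bound for \texorpdfstring{$M(X)$}{M(X)}}

\begin{proposition}\label{mainterm}
We have $M(X)\gg\cX\cL^{-18}$.
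\end{proposition}

We first establish the level of distribution of $\cS$. The proof of the proposition then divides according to the number of split blocks.

\subsection{Summing over the moduli}
Put $I_0=(X/|A_1|,2X/|A_1|]$, so that $\cX=2\delta_1|I_0|$. Define
\[
\cD(d_1,d_2)=\sup_{I,\,b_1,\,b_2}\Big|\#\{(m_1,m_2)\in\cS:\ m_1\in I,\ m_i\equiv b_i\ (\mathrm{mod}\ d_i)\}-\frac{2\delta_1|I|}{d_1d_2}\Big|,
\]
where $I$ runs over the subintervals of $I_0$.

\begin{proposition}\label{level}
For $1\le Z\le X$ we have
\[
\sum_{d_1d_2\le Z}\cD(d_1,d_2)\ll H^2X\Theta^{1/4},\qquad\text{where}\quad\Theta=Z/X+X^{-\kappa/2}.
\]
\end{proposition}

\begin{proof}
Put $\xi=A_1/A_2$ and $K=\lceil\Theta^{-1/4}\rceil$. Note that $H^{-1}\le|\xi|\le H$. An integer $m_1\in I$ has a partner $m_2\equiv b_2\pmod{d_2}$ in $\cS$ exactly when
\[
\Big\|\frac{\xi m_1+b_2-\eta/A_2}{d_2}\Big\|<\frac{\delta_1}{d_2}.
\]
Here $m_1$ runs over a progression with $|I|/d_1+O(1)\ll X/d_1$ terms. We use the Selberg polynomials of degree $Kd_2$ for this arc \cite[Chapter 1, Theorem 1]{Mo}. Their coefficients are $O(1/d_2)$, and so
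\begin{equation}\label{ET}
\cD(d_1,d_2)\ll\frac X{Kd_1d_2}+\sum_{j\le Kd_2}\frac1{d_2}\min\Big(\frac X{d_1},\Big\|\frac{j\xi d_1}{d_2}\Big\|^{-1}\Big).
\end{equation}
The first term contributes $O(X\cL^2/K)$ in total.

In the second term put $n=jd_1\le Kd_1d_2$, and let $n'$ be a multiple of $d_2$ nearest to $\xi n$. Then $|n'|\le2|\xi|n$, and the summand is at most
\[
m(n,n')=\min\big(KX/n,\ |\xi n-n'|^{-1}\big).
\]
The triples $(d_1,d_2,j)$ with $n'=0$ contribute at most $\sum H/(jd_1)\ll HZ\cL$. Any other pair $(n,n')$ arises from at most $\tau(n)\tau(|n'|)$ triples.

Restrict to $T/2<n\le T$, where $1\le T\le KZ$, and put $\psi=1+|\xi n-n'|$. In the following sums $0<|n'|\le2|\xi|n$. The fourth moment of the divisor function gives
\[
\sum_{n,n'}\frac{\tau(n)^2\tau(|n'|)^2}{\psi}\le\sum_{n,n'}\frac{\tau(n)^4+\tau(|n'|)^4}{\psi}\ll HT\cL^{16}.
\]
Let $q$ be the denominator given by Lemma \ref{dioph}. We separate the integer $n'$ nearest to $\xi n$ and apply \cite[Lemma 2.2]{Va97} to obtain
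\[
\sum_{n,n'}\psi\,m(n,n')^2\ll T\cL+\frac{KX}T\sum_{n\le KZ}\min\Big(\frac{KX}n,\frac1{\|\xi n\|}\Big)
\ll\frac{KX}T\Big(\frac{KX}q+KZ+q\Big)\cL .
\]
This is $O(K^2X^2\Theta\cL/T)$. By Cauchy's inequality, each dyadic range contributes $O(H^{1/2}KX\Theta^{1/2}\cL^9)$. Altogether the sum of \eqref{ET} is
\[
\ll X\cL^2/K+HZ\cL+H^{1/2}KX\Theta^{1/2}\cL^{10}\ll H^2X\Theta^{1/4}.\qedhere
\]
\end{proof}

Since $\cX\ge XH^{-3}$, we deduce that
\begin{equation}\label{levels}
\sum_{d_1d_2\le XH^{-44}}\cD(d_1,d_2)\ll\cX H^{-6},\qquad
\sum_{d_1d_2\le X^{1-\sigma}}\cD(d_1,d_2)\ll_\sigma\cX X^{-\sigma'},
\end{equation}
for every fixed $\sigma\in(0,1)$ and some $\sigma'=\sigma'(\sigma,\kappa)>0$. From here on we work in
\[
\cS^*=\{(m_1,m_2)\in\cS:\ m_1\equiv m_2\equiv1\ (\mathrm{mod}\ \Delta)\}.
\]

\subsection{Neither block is split}
Call $\ell$ \emph{inert} for $m_i$ if $\chi_i(\ell)=-1$. By Lemma \ref{genus}, $M(X)$ counts every point of $\cS^*$ in which neither coordinate has an inert prime factor. We sift almost to $X^{1/2}$ and then remove pairs of large inert primes. This scheme goes back to Iwaniec \cite{Iw72}; see also \cite{FI09}.

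List the pairs $(i,\ell)$ with $\ell\nmid\Delta$ and $\chi_i(\ell)=-1$ as $(i_j,\ell_j)$, with $\ell_j$ non-decreasing. Let $p^{(j)}$ be the $j$-th prime. The prime number theorem in progressions gives $\ell_j\sim p^{(j)}$ and
\[
\sum_{j\le J}\frac1{\ell_j}=\log\log p^{(J)}+\text{const}+O\Big(\frac1{\log p^{(J)}}\Big).
\]
Attach to $p^{(j)}$ the subset of $\cS^*$ on which $\ell_j\mid m_{i_j}$, with $g(p^{(j)})=1/\ell_j$ and $\cM=\cX/\Delta^2$. This is a linear sieve problem. A squarefree $d$ corresponds injectively to a pair $(d_1,d_2)$ with $d_1d_2\le d^{1+o(1)}$, and $|\mathfrak r_d|\le\cD(\Delta d_1,\Delta d_2)$.

Fix $\sigma\in(0,1/20)$ and apply Lemma \ref{sieve}(ii) with $y=2X^{1/2-\sigma}$ and $s=2+2\sigma$. As $y^s\ll X^{1-\sigma-2\sigma^2}$, the remainder is negligible by \eqref{levels}. We find
\begin{equation}\label{survive}
\gg\sigma\cX/\cL
\end{equation}
points of $\cS^*$ in which neither coordinate has an inert prime factor below $X^{1/2-\sigma}$. Here and below $X$ is large in terms of $\sigma$, and the implied constants do not depend on $\sigma$.

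Suppose that at such a point $m_1$ still has an inert prime factor. Since $\chi_1(m_1)=1$ and $m_1\le X$, it has exactly two, counted with multiplicity. Thus $m_1=npp'$, where
\[
X^{1/2-\sigma}\le p\le p',\qquad p\le X^{1/2},\qquad n\le X^{2\sigma},\qquad np\le X^{1/2+\sigma},
\]
and $\chi_1(\ell)=1$ for every $\ell\mid n$. Fix $n$ and $p$, which are coprime to $\Delta$. Among the points of $\cS^*$ with $np\mid m_1$, remove for each $\ell<X^{1/10}$ with $\ell\nmid\Delta$ those with $\ell\mid m_1/(np)$. If $\chi_2(\ell)=-1$, remove also those with $\ell\mid m_2$. For this problem $V\ll\cL^{-3/2}$, so Lemma \ref{sieve}(i) with $s=1$ gives a main term $O(\cX/(np\cL^{3/2}))$.

By inclusion--exclusion, the remainders are bounded by sums of terms $\cD(\Delta npe_1,\Delta e_2)$ with $e_1,e_2\le X^{1/10}$. The product of the two moduli is at most $X^{4/5}$, and each pair of moduli occurs $X^{o(1)}$ times in all. So the remainders are negligible by \eqref{levels}. The number of points to be discarded is therefore
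\[
\ll\frac{\cX}{\cL^{3/2}}\sum_n\frac1n\sum_p\frac1p\ll\frac{\cX}{\cL^{3/2}}\,(\sigma\cL)^{1/2}\,\sigma=\frac{\sigma^{3/2}\cX}{\cL}.
\]
The same bound holds with $m_2$ in place of $m_1$. Comparing with \eqref{survive} and choosing $\sigma$ small, we get $M(X)\gg\cX/\cL$.

\subsection{Both blocks are split}
In the rest of this section $r$ denotes a prime in $(R,2R]$ with $r\equiv1\pmod\Delta$. We have $\sum_r1/r\asymp1/\cL$, and a positive integer up to $X$ has at most two such factors.

Suppose that $Q_i$ is split and that $m_i=rr'$ is a coordinate of a point of $\cS^*$. Then $r'\equiv1\pmod\Delta$, and the integers $u=(r+r')/2$ and $v=(r'-r)/(2h_0)$ satisfy
\[
u-h_0v=r,\qquad u^2+hv^2=m_i,\qquad u\equiv1\ (\mathrm{mod}\ W),\qquad|v|\le X_i/R .
\]
Their only possible common prime factor is $r>w$. Hence $m_i\in\cN_i$.

By the first bound in \eqref{levels}, the number of $(r_1,r_2,m_1,m_2)$ with $(m_1,m_2)\in\cS^*$ and $r_i\mid m_i$ is
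\[
\frac{\cX}{\Delta^2}\Big(\sum_r\frac1r\Big)^2+O(\cX H^{-6}).
\]
When both blocks are split, this gives $M(X)\gg\cX/\cL^2$.

\subsection{Exactly one block is split}
Here $Q_2$ is split and $\chi=\chi_1$ is non-principal. For $(m,\Delta)=1$ put
\[
\varrho(m)=\prod_{\ell\mid m}(1+\chi(\ell))=\sum_{f^2\mid m}\mu(f)\sum_{d\mid m/f^2}\chi(d),
\]
where $\mu$ is now the M\"obius function, and consider
\[
\Sigma=\sum_r\ \sum_{(m_1,m_2)\in\cS^*,\ r\mid m_2}\varrho(m_1).
\]
By Lemma \ref{genus} and the previous subsection, every point that contributes to $\Sigma$ is counted by $M(X)$.

The terms with $f>H^5$ contribute $O(X\cL H^{-5})=O(\cX/H)$. For $f\le H^5$ we have $\chi(m_1/f^2)=1$. Unless $m_1$ is a square, which is negligible, the sum over $d$ is therefore twice its part with $d^2f^2<m_1$. For given $r$, $f$ and $d$ we then count points with $m_1$ in an interval, in residue classes to the moduli $\Delta df^2$ and $\Delta r$. The product of these moduli is at most $XH^{-44}$, and each pair occurs at most $H^5$ times. So \eqref{levels} gives
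\[
\Sigma=\frac{4\delta_1}{\Delta^2}\sum_r\frac1r\int_{I_0}\ \sum_{\substack{f\le H^5\\(f,\Delta)=1}}\frac{\mu(f)}{f^2}\sum_{\substack{d<\sqrt t/f\\(d,\Delta)=1}}\frac{\chi(d)}d\,dt+O(\cX/H).
\]
The integrand tends uniformly to $L(1,\chi\chi_0)/L(2,\chi_0)>0$, where $\chi_0$ is the principal character modulo $\Delta$. Thus $\Sigma\gg\cX/\cL$.

It remains to remove the weight $\varrho\le\tau$. Every $m>1$ can be written as $d\ell d'$ with $d,d'\le\sqrt m$, so $\tau(m)^2\le4\sum_{d\mid m,\,d\le\sqrt m}\tau(d)^4$. By \eqref{levels}, the sum of $\tau(m_1)^2$ over $\cS$ is $O(\cX\cL^{16})$. Cauchy's inequality now gives $M(X)\gg\cX\cL^{-18}$, which completes the proof of Proposition \ref{mainterm}. \qed

\section{Initial reduction of \texorpdfstring{$E_i(X)$}{Ei(X)}}

We fix $i$ and drop it from the notation. With $\delta$ as in \eqref{bohr}, put $J=\lfloor1/(2\delta)\rfloor\le H^2$ and
\[
\Phi(t)=\frac{\pi^2}4\Big(\frac{\sin\pi Jt}{J\sin\pi t}\Big)^2=\sum_{|j|<J}\phi_je(jt).
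\]
Then $\Phi\ge0$, and $\Phi(t)\ge1$ for $\|t\|\le\delta$. Moreover $\phi_0\asymp\delta$ and $\sum_j|\phi_j|\ll1$. We majorise the Bohr set \eqref{bohr} by
\[
\nu(\alpha)=\mathbf 1_{\cB}(\alpha)\,\Phi(\vt\Nm\alpha+\beta),\qquad\text{and put}\quad\cM=\phi_0|\cB|\asymp\cX .
\]

\begin{lemma}\label{weyl}
For $d\le\exp(\cL^{1/2})$ and every $\alpha_0\in\cO$,
\[
\sum_{\alpha\equiv\alpha_0\ (\mathrm{mod}\ d)}\nu(\alpha)=\frac{\cM}{d^2}+O(X^{1-\kappa/5}).
\]
In particular $\sum_\alpha\nu(\alpha)\ll\cX$.
\end{lemma}

\begin{proof}
The frequency $j=0$ gives $\cM/d^2+O(X^{1/2+o(1)})$. For $j\neq0$, fix one of the $X^{1/2+o(1)}$ values of $v$. The sum over $u$ is then a quadratic Weyl sum of length at most $X^{1/2+o(1)}$, with leading coefficient $j\vt d^2$. Lemma \ref{dioph} applies to this coefficient. By Weyl's inequality \cite[Lemma 2.4]{Va97}, the sum is at most
\[
X^{o(1)}\big(X^{1/2}q^{-1/2}+X^{1/4}+q^{1/2}\big)\le X^{1/2-\kappa/4+o(1)}.\qedhere
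\]
\end{proof}

For an even function $f$ write
\[
\cR_f(\alpha)=2^{-k}\sum_{\gamma\in\Gamma}f(x(\gamma\alpha))f(y(\gamma\alpha)),
\]
and define
\[
\Eloc(X)=\sum_\alpha\nu(\alpha)\big|\cR_{\Lambda_z}(\alpha)-\cR_{\Lambda_w}(\alpha)\big|^2,\qquad
\Eunif(X)=\sum_\alpha\nu(\alpha)\big|\cR_{\Lambda'}(\alpha)-\cR_{\Lambda^*}(\alpha)\big|^2 .
\]
Let $\alpha$ be counted by $E_i(X)$. Then $\nu(\alpha)\ge1$ and $\cR_{\Lambda'}(\alpha)=0$, while $\cR_{\Lambda_w}(\alpha)\gg k^{-4}$ by Proposition \ref{mult}(iii). If $\cR_{\Lambda_z}(\alpha)\le\frac12\cR_{\Lambda_w}(\alpha)$, then $\alpha$ contributes $\gg k^{-8}$ to $\Eloc(X)$. Otherwise Lemma \ref{model} gives $\cR_{\Lambda^*}(\alpha)\gg2^{-k/10}k^{-4}$. Consequently
\begin{equation}\label{split}
E_i(X)\ll k^8\Eloc(X)+2^{k/5}k^8\Eunif(X).
\end{equation}

On expanding the square, each variance becomes an average over $\gamma,\gamma'\in\Gamma$. All four weights are $O(\cL)$ on $[-Y,Y]$, so by Lemma \ref{weyl} the terms with $\gamma=\gamma'$ contribute
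\begin{equation}\label{diag}
O(2^{-k}\cL^4\cX)
\end{equation}
to each. In the next two sections we fix $\gamma\ne\gamma'$ and write
\[
(L_0,L_1,L_2,L_3)=\big(x(\gamma\alpha),\,y(\gamma\alpha),\,x(\gamma'\alpha),\,y(\gamma'\alpha)\big).
\]
These linear forms in $\alpha$ are pairwise non-proportional, and their coefficients are $O(e^{k^2})$.

\section{Analysis of \texorpdfstring{$\Eloc(X)$}{Eloc(X)}}

\begin{proposition}\label{loc}
We have $\Eloc(X)\ll\cX\cL^4/w$.
\end{proposition}

\begin{proof}
Note that $w<z$. For $z_1,z_2\in\{w,z\}$ put
\[
T(z_1,z_2)=\sum_\alpha\nu(\alpha)\Lambda_{z_1}(L_0)\Lambda_{z_1}(L_1)\Lambda_{z_2}(L_2)\Lambda_{z_2}(L_3).
\]
In view of \eqref{diag}, it suffices to bound $T(z,z)-T(z,w)-T(w,z)+T(w,w)$.

At a prime $\ell<z$, the sum $T(z_1,z_2)$ requires $n_\ell\in\{0,2,4\}$ of the forms to be non-zero modulo $\ell$. Let $g(\ell)$ be the proportion of $\alpha$ modulo $\ell$ for which this fails. By Proposition \ref{mult}(ii), we have $g(\ell)=1/\ell$ for $\ell\mid W$. The other primes are at least $7$ and satisfy $g(\ell)\le4/\ell$. Since $\nu\ge0$, we may apply Lemma \ref{sieve}(i), and we take $s=\cL^{1/3}$. Then $z^s\le\exp(\cL^{1/2})$ and $e^{-s}\le1/w$, and Lemma \ref{weyl} gives $\mathfrak r_d\ll d^2X^{1-\kappa/5}$. Hence
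\[
T(z_1,z_2)=\cM\prod_{\ell<z}\mathfrak b_\ell+O(\cX\cL^4/w),\qquad\mathfrak b_\ell=(1-g(\ell))\Big(1-\frac1\ell\Big)^{-n_\ell}.
\]

The product over $\ell<w$ does not depend on $(z_1,z_2)$, and it is $O(k^4)$. For $\ell\ge w$ we always have $\mathfrak b_\ell=1+O(1/\ell)$. If the four forms are pairwise independent modulo $\ell$, then $\mathfrak b_\ell=1+O(1/\ell^2)$. The product of their six determinants is a non-zero integer of size $\exp(O(k^2))$, so only $O(k^2)$ primes fail this condition. The product over $w\le\ell<z$ is therefore $1+O(k^2/w)$. The main terms cancel in the alternating sum, leaving $O(\cX k^6/w+\cX\cL^4/w)$.
\end{proof}

\section{Analysis of \texorpdfstring{$\Eunif(X)$}{Eunif(X)}}

\begin{proposition}\label{unif}
We have $\Eunif(X)\ll2^{-k}\cL^4\cX$.
\end{proposition}

\begin{proof}
Put $f=\Lambda'-\Lambda^*$, so that
\[
\Lambda'(L_0)\Lambda'(L_1)-\Lambda^*(L_0)\Lambda^*(L_1)=f(L_0)\Lambda'(L_1)+\Lambda^*(L_0)f(L_1).
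\]
The term of $\Eunif(X)$ belonging to $\gamma\neq\gamma'$ thus splits into four sums. In each of them one of the four forms carries $f$, and the other three carry functions that are $O(\cL)$. Insert the Fourier expansion of $\Phi$ and apply Lemma \ref{gvn} with $\Psi(\alpha)=j\vt\Nm\alpha$. By Lemma \ref{model}, each sum is
\[
\ll Y^2\cL^5e^{-k^4}=X\cL^5e^{2k^3-k^4}\ll2^{-k}\cX,
\]
since $\cX\ge Xe^{-6k^2}$. Together with \eqref{diag}, this proves the proposition.
\end{proof}

\section{Balancing the error terms}

We have $k^8\le\cL$ and $w\le2^{k/2}$. Inserting Propositions \ref{loc} and \ref{unif} into \eqref{split} therefore gives
\[
E_i(X)\ll\cX\cL^5\big(w^{-1}+2^{-4k/5}\big)\ll\cX\cL^5/w .
\]
As $w\ge2^{c_1\cL^c}$, this is $o(\cX\cL^{-18})$. By \eqref{decomp} and Proposition \ref{mainterm},
\[
S(X)\gg\cX\cL^{-18}=X^{1-o(1)}.
\]
The primes counted by $S(X)$ are at most $Y=X^{1/2+o(1)}$, and $\ve=e^{-k}\le\exp(-\cL^c)$. This proves Theorem \ref{scale}, and with it Theorems \ref{main} and \ref{definite}. \qed

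\appendix

\section{Construction of the multipliers}\label{appA}

We prove Proposition \ref{mult}. The idea that random subset products equidistribute in a finite abelian group is due to Erd\H{o}s and R\'enyi \cite{ER}.

Fix an absolute $s_0\ge1$ for which the term $O(e^{-s_0})$ in Lemma \ref{sieve}(i) is at most $1/20$ in absolute value. Put $c_1=1/(60s_0)$, so that $w^{s_0}=2^{k/60}$. As $k$ is large, $w>W$. Let
\[
\mathcal T=\{t\in\Z:\ 2^k<t\le2^{k+1},\ (t^2+h,P(w))=1\}.
\]
Lemma \ref{sieve}(i) gives $|\mathcal T|\gg2^k/k^2$. Choose $t_1,\dots,t_k$ independently and uniformly from $\mathcal T$, and put $\pi_j=t_j+\varpi$ and $\bar\pi_j=t_j-\varpi$. Let $\Gamma$ be the family of the $2^k$ products $\gamma_1\cdots\gamma_k$ with $\gamma_j\in\{\pi_j,\bar\pi_j\}$. They all have norm $D=\prod_j(t_j^2+h)$, and the stated bounds for $D$ and for the coordinates are immediate.

\subsection{Two likely events}
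For $\ell\nmid W$, the group $T_\ell=(\cO/\ell\cO)^\times/\F_\ell^\times$ is cyclic of even order $\ell-\chi(\ell)\ge6$. The map $t\mapsto t+\varpi$ is a bijection from the classes $t$ modulo $\ell$ with $\ell\nmid t^2+h$ onto $T_\ell\setminus\{1\}$. In what follows $d$ denotes a divisor of $P(w)$ with $(d,W)=1$ and $d\le w^{s_0}$, and $T_d=\prod_{\ell\mid d}T_\ell$.

Apply Lemma \ref{sieve}(i) with $s=s_0$ in each class $t$ modulo $d$ with $(t^2+h,d)=1$. The main term is the same for all these classes and is $\gg2^{59k/60}/k^2$, while the remainder is $O(w^{2s_0})$. So the numbers of elements of $\mathcal T$ in these classes agree with a common value up to a relative error of $1/10$. A non-trivial character $\psi$ of $T_d$ has mean at most $1/5$ in absolute value on $\prod_{\ell\mid d}(T_\ell\setminus\{1\})$. Therefore
\[
|\mathbb E\,\psi(\pi_j)|\le\tfrac15+\tfrac29<\tfrac12 .
\]
In $T_d$ we have $\bar\pi_j=\pi_j^{-1}$, and hence
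\[
\widehat\Gamma(\psi):=2^{-k}\sum_{\gamma\in\Gamma}\psi(\gamma)=\prod_{j=1}^k\Re\psi(\pi_j).
\]
If $\psi^2\ne1$, then $(\Re\psi)^2=\frac12+\frac12\Re\psi^2$ gives $\mathbb E|\widehat\Gamma(\psi)|^2\le(3/4)^k$. There are at most $w^{3s_0}=2^{k/20}$ pairs $(d,\psi)$, and $(3/4)^{1/2}<2^{-1/5}$. By Markov's inequality,
\begin{equation}\label{chars}
\sum_d\ \sum_{\psi\in\widehat{T_d},\ \psi^2\ne1}|\widehat\Gamma(\psi)|\le2^{-k/10}
\end{equation}
with probability $1-o(1)$.

Next, $\Nm\pi_j$ has $O(k)$ prime factors, all at least $w$. A given prime $\ell\ge w$ divides $\Nm\pi_{j'}$ with probability $O(k^2/w)$. So the norms $\Nm\pi_j$ are pairwise coprime with probability $1-O(k^5/w)$. We fix $t_1,\dots,t_k$ for which both events occur.

\subsection{Proof of (i) and (ii)}
The two forms belonging to a single $\gamma$ have determinant $WQ_0D\neq0$. Suppose that $\gamma$ contains $\pi_j$ and $\gamma'$ contains $\bar\pi_j$. Let $L$ be a form belonging to $\gamma$ and $L'$ one belonging to $\gamma'$. Take a prime $\ell\mid\Nm\pi_j$. Then $\ell\nmid2t_jW$, the other factors of $\gamma$ and $\gamma'$ are units modulo $\ell$, and $\pi_j^2\equiv2t_j\pi_j\pmod\ell$. Thus $\gamma\bar\pi_j\equiv0$ and $\gamma\pi_j\not\equiv0\pmod \ell$. By \eqref{safe},
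\[
L(\bar\pi_j)\equiv0,\qquad L(\pi_j)\not\equiv0\pmod\ell .
\]
The same holds for $L'$ with $\pi_j$ and $\bar\pi_j$ exchanged. So $L$ and $L'$ are independent. This proves (i), and shows that the $2^k$ products are distinct.

The same computation gives (ii) for $\ell\mid D$. For $\ell\nmid WD$ it follows from the determinant. For $\ell\mid W$, write $\gamma=g_0+g_1\varpi$. Then $g_0^2\equiv D\not\equiv0\pmod\ell$, and the two forms are congruent to $x_0g_0u$ and $y_0g_0u$.

\subsection{Proof of (iii)}
Let $\alpha$ be admissible. Every $\gamma\in\Gamma$ is a unit modulo each $\ell<w$. By \eqref{safe}, a prime $\ell<w$ dividing $W\Nm\alpha$ never divides $x(\gamma\alpha)y(\gamma\alpha)$. For any other $\ell<w$, divisibility by $\ell$ means that $\gamma$ is one of at most two elements of $T_\ell$.

All of $\Gamma$ lies in the coset $\gamma_0T_\ell^2$, where $\gamma_0=\pi_1\cdots\pi_k$. Let $g(\ell)$ be the proportion of this coset that is excluded, so that $g(\ell)\le4/(\ell-1)\le\min(5/\ell,2/3)$. By orthogonality, the proportion of $\Gamma$ that maps to a given element of $\gamma_0T_d^2$ is
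\[
\frac1{|T_d^2|}+O\Big(\frac1{|T_d|}\sum_{\psi^2\neq1}|\widehat\Gamma(\psi)|\Big).
\]
Hence, for the uniform probability measure on $\Gamma$, we have $\mathfrak r_d\ll\sum_{\psi^2\ne1}|\widehat\Gamma(\psi)|$. By Lemma \ref{sieve}(i) with $s=s_0$ and \eqref{chars}, the proportion of $\Gamma$ that survives is at least
\[
\tfrac12\prod_{7\le\ell<w}\Big(1-\frac4{\ell-1}\Big)-O(2^{-k/10})\gg k^{-4}.
\]
This completes the proof of Proposition \ref{mult}. \qed

\section{Representation by the principal form}

We prove Lemma \ref{genus}. Let $\mathcal C$ be the group of proper classes of primitive binary forms of the non-square discriminant $-4h$, taken positive definite when $h>0$. We use three classical facts; see \cite[Chapter 14]{Ca}.
\begin{enumerate}
\item Each class properly represents positive integers coprime to any given number, and a class and its inverse represent the same integers.
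\item If two coprime integers are properly represented by two classes, then their product is properly represented by the product class.
\item The principal genus consists of the squares in $\mathcal C$.
\end{enumerate}

For each $\mathfrak c\in\mathcal C$ choose positive integers $n_{\mathfrak c}$ and $n'_{\mathfrak c}$ properly represented by $\mathfrak c$. Make all these integers coprime to each other and to $2h$, and let $G$ be their product. Then $n_{\mathfrak c}n'_{\mathfrak c}$ is properly represented both by the principal class and by $\mathfrak c^{-2}$. It follows that $G$ is properly represented by every square class.

Let $m$ be as in the lemma. The congruence $t^2\equiv-h\pmod m$ is soluble, so $m$ is properly represented by some class in $\mathcal C$. Since $m\equiv1\pmod{4h}$, this class lies in the principal genus and is a square. As $(m,G)=1$, the principal class properly represents $Gm$. That is, $Gm=u^2+hv^2$ with $(u,v)=1$. We have $(u,W)=1$ because $(Gm,h)=1$.

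For $h>0$ the bound on $u$ and $v$ is clear. For $h<0$, multiply $u+v\varpi$ by a power of a fixed non-torsion unit of norm one in $\cO$, chosen so that its two real embeddings have comparable size. This preserves the norm and both coprimality conditions, and gives $|u|,|v|\ll\sqrt m$. \qed

\end{document}
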